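\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{times}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[letterpaper, margin=0.9in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\allowdisplaybreaks

\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Spectral vertex sparsifiers for planar networks with polylogarithmic dependence on the accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct sparse approximations of the Schur complement, or discrete Steklov--Poincar\'e operator, of a planar electrical network. The conductances are arbitrary positive numbers and the $k$ terminals may lie anywhere in the graph. We show that the Schur complement on the terminals is reproduced, with relative spectral error $\eps$, by a network with positive conductances that has $O(k)$ vertices and $O(k\log^{17}(1/\eps))$ edges. The previously known bound that is linear in $k$ is $O(k/\eps^2)$. The additional vertices are selected greedily, using a potential that is summed over all conductance scales. The main step is to prove that the random walk excursions between many mutually coupled terminals have a hub, that is, a single vertex visited by an inverse polylogarithmic fraction of them. A non-overlapping domain decomposition then removes the dependence on the size of the network. We also prove a lower bound of order $k\log^{1/6}(1/\eps)$, so a polylogarithmic factor is necessary.
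\end{abstract}

\section{Introduction}
In this paper we study how many resistors are needed to reproduce the response of a planar electrical network at $k$ of its vertices, called terminals. The response is the Schur complement of the graph Laplacian, which is in general a dense matrix. It appears as the interface operator in substructuring methods for elliptic problems \cite{TW}, as the datum of the discrete inverse conductivity problem \cite{CM,CIM}, and in fast algorithms for linear systems, flows, and effective resistances \cite{KLPSS,MP,GHP}. A network that contains the terminals and has the same response up to a factor $1\pm\eps$ is called a spectral vertex sparsifier. Its other vertices are called Steiner vertices.

For general graphs, applying the theorem of Batson, Spielman, and Srivastava \cite{BSS} to the Schur complement gives a sparsifier with $O(k/\eps^2)$ edges. The factor $\eps^{-2}$ cannot be avoided by any data structure \cite{ACKQWZ,CKST}. Without Steiner vertices it is needed even when the input is a star, as noted in \cite{LS}. The work closest to ours is that of Li and Schild \cite{LS}, who allow Steiner vertices and obtain a reweighted minor with $O(k\log k/\eps^2)$ edges. For planar networks with all terminals on one face, the response can be reproduced exactly with $k(k-1)/2$ edges \cite{CIM,CGV}. The analogous problems for planar distances and cuts have solutions of size nearly linear in $k$ and polynomial in $1/\eps$ \cite{CKT,CT,FGMPP}. Polylogarithmic dependence on $1/\eps$ is known for hierarchical matrices \cite{BH} and sparse Cholesky factors \cite{SSO} of elliptic operators. Those estimates depend on the mesh geometry and the coefficient contrast, and the approximations are not networks. We are not aware of an earlier bound for planar spectral vertex sparsifiers that is nearly linear in $k$ and subpolynomial in $1/\eps$.

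We show here that the worst-case dependence on $1/\eps$ for planar networks is polylogarithmic. Every planar network has a sparsifier with
\[
O(k)\ \text{vertices and}\ O\big(k\log^{17}(1/\eps)\big)\ \text{edges},
\]
see Theorem~\ref{thm:main}. The constants are absolute. They do not depend on the size of the network, on the conductances, or on the position of the terminals. In the other direction, some planar networks require $\Omega(k\log^{1/6}(1/\eps))$ edges, see Theorem~\ref{thm:lower}. The sparsifier that we construct is in general not planar, and we have not tried to optimize the two exponents.

Our construction enlarges the set of terminals until the Schur complement becomes nearly sparse. An off-diagonal entry of the Schur complement is the weight of the random walk excursions between two terminals. Making a vertex a terminal removes the excursions through it and creates one new row. If some vertex is coupled to $N$ terminals, then these terminals are coupled to each other, and by planarity the flows between them must cross. From two crossing flows we build a vortex flow that has small energy and integer sources. A rounding argument based on Foster's theorem then yields a single vertex at the crossing that is visited with inverse polylogarithmic probability. It follows that about $N^2$ entries can be reduced at the price of about $N$ new ones. To treat arbitrary contrast, we carry out this argument simultaneously on a sequence of contracted networks.

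The paper has the following structure. Section~\ref{sec:model} introduces the problem and its random walk interpretation. In Section~\ref{sec:analysis} we analyze the entries of the Schur complement and establish the existence of hubs. The sparsifier is constructed in Section~\ref{sec:construction}, and the lower bound is proved in Section~\ref{sec:lower}. Section~\ref{sec:concl} lists some remaining questions.

\section{Model problem}\label{sec:model}
A network $G=(V,E,w)$ is a finite connected graph with conductances $w_{xy}>0$ on its edges. Loops are discarded and parallel edges are merged, so a planar network with $n$ vertices has at most $3n$ edges. We write $C$ and $c$ for positive absolute constants that may change from line to line, and we always take $0<\eps\le 1/2$.

\subsection{Schur complements and sparsifiers}
Let $\cE(\varphi)=\sum_{xy\in E}w_{xy}(\varphi(x)-\varphi(y))^2$. Given a nonempty set $T\subset V$ of terminals, we call the other vertices free. For $\varphi:T\to\R$, the Schur complement $S_G^T(\varphi)$ is the least energy of an extension of $\varphi$ to $V$. It has the form
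\begin{equation}\label{schur}
S_G^T(\varphi)=\sum_{\{u,v\}\subset T}W^T(u,v)\,(\varphi(u)-\varphi(v))^2,\qquad W^T(u,v)\ge 0 .
\end{equation}
A network $\widetilde G$ whose vertex set contains $K\subset V$ is an $\eps$-sparsifier of $(G,K)$ if
\[
(1-\eps)S_G^K\le S_{\widetilde G}^K\le(1+\eps)S_G^K .
\]

\subsection{Excursions}
We recall some standard facts, see \cite[Chapter 2]{LP}. Fix $T$ and write $W=W^T$. Consider the random walk with transition probabilities proportional to $w$, stopped on $T$. Let $h_u(x)$ be the probability that the walk from $x$ stops at $u\in T$. Let $g$ be the inverse of the block of the Laplacian on the free vertices, extended by zero to $T$. The walk from $y$ visits a free vertex $x$ with probability $\bP_y(x)=g(x,y)/g(x,x)$. We set
\[
\rho(x,y)=\frac{g(x,y)}{\sqrt{g(x,x)g(y,y)}} .
\]

An excursion from $u\in T$ is a walk $u=x_0,x_1,\dots,x_r\in T$ whose intermediate vertices are free. Its weight is $w_{x_0x_1}$ times the probability of the remaining steps, and is invariant under reversal. The excursions from $u$ to $v\ne u$ have total weight $W(u,v)$. The excursions from $u$ that visit a free vertex $x$ have total weight
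\[
W(x,u):=W^{T\cup\{x\}}(x,u)=h_u(x)/g(x,x).
\]
Hence, for a pair $\pi=\{u,v\}$ with $W(u,v)>0$, the fraction of its excursions that visit $x$ is
\begin{equation}\label{update}
p_\pi(x)=\frac{h_u(x)h_v(x)}{g(x,x)W(u,v)},\qquad\text{and}\qquad W^{T\cup\{x\}}(u,v)=(1-p_\pi(x))\,W(u,v).
\end{equation}
We call $G$ normalized if $\sum_{xy\in E}w_{xy}\le1$. In this case $W\le 1$ and $g(x,x)\ge1$, and therefore
\begin{equation}\label{clique}
W(u,v)\ge W(x,u)h_v(x)\ge W(x,u)W(x,v)\quad\text{for every free vertex } x .
\end{equation}

\section{Analysis of the Schur complement}\label{sec:analysis}
In this section, except in Lemma~\ref{lem:charge}, $G$ is a normalized planar network with at most $n$ vertices and terminal set $T$. We fix $\Lambda\ge\max\{\Lambda_0,\log n\}$, where $\Lambda_0$ is a sufficiently large absolute constant. A pair $\{u,v\}\subset T$ is called admissible if $W(u,v)\ge e^{-\Lambda}$.

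\subsection{Counting estimates}
We first bound the number of large entries, using the sampling technique of Clarkson and Shor \cite{CS}.

\begin{lemma}\label{lem:count}
Let $0<t\le1$. Assume that for every free vertex $z$ there are at most $D$ terminals $u$ with $W(z,u)\ge t^2/(8n^4)$. Then any $S\subset T$ contains at most $12(D+1)|S|$ pairs with $W(u,v)\ge t$.
\end{lemma}
\begin{proof}
At most $3|S|$ of these pairs are edges of $G$. Let $\pi=\{u,v\}$ be one of the others. Some free vertex $z_\pi$ is visited by excursions from $u$ to $v$ of total weight at least $t/n$. Call a free vertex $y$ light if those among them that also visit $y$ have weight less than $t/(2n^2)$. One of these excursions has no light vertex, and we extract from it a simple path $P_\pi$ from $u$ to $v$.

For a free vertex $y$ of $P_\pi$ we have $W(y,u),W(y,v)\ge t/(2n^2)$. An excursion through $y$ and $z_\pi$, or its reversal, visits $z_\pi$ at or after its first visit to $y$. Thus $t/(2n^2)\le (W(y,u)+W(y,v))\bP_y(z_\pi)\le2\bP_y(z_\pi)$. If $y$ also lies on $P_{\pi'}$, then for $u'\in\pi'$,
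\[
W(z_\pi,u')\ge W(y,u')\,\bP_y(z_\pi)\ge t^2/(8n^4).
\]
Let $B_\pi$ be the set of all terminals $u'$ with $W(z_\pi,u')\ge t^2/(8n^4)$, so that $|B_\pi|\le D$.

Select each element of $S$ independently with probability $q=1/(D+1)$. Retain $\pi$ if $u$ and $v$ are selected and no other element of $B_\pi$ is. This has probability at least $q^2/e$. The paths of distinct retained pairs share no free vertex, so the retained pairs form a planar graph on the selected vertices. Their expected number is thus at most $3q|S|$. The total number of pairs is then at most $3|S|+3e(D+1)|S|$.
\end{proof}

The next result shows that the frequently visited vertices lie close to a few points. These points play the role of the portals on shortest paths in \cite{Thorup}.

\begin{lemma}\label{lem:portal}
Let $\pi$ be admissible, $0<\theta\le 1$, $U=\{x: p_\pi(x)\ge\theta\}$, and $M=\lceil 7\Lambda/\theta\rceil$. There is a set $Z\subset U$ with $|Z|\le M$ such that every $x\in U$ satisfies $\rho(x,z)\ge1/(2M)$ for some $z\in Z$.
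\end{lemma}
\begin{proof}
Let $Z$ be a maximal subset of $U$ whose distinct points satisfy $\rho<1/(2M)$, and suppose that it has a subset $Y$ with $M$ points. Let $\pi=\{u,v\}$. The excursions from $u$ to $v$ that visit distinct points $y_1,\dots,y_r\in Y$ in this order have weight at most
\[
W(y_1,u)\prod_{l=1}^{r-1}\bP_{y_l}(y_{l+1})\;h_v(y_r)
=\frac{h_u(y_1)h_v(y_r)}{\sqrt{g(y_1,y_1)g(y_r,y_r)}}\prod_{l=1}^{r-1}\rho(y_l,y_{l+1})\le\prod_{l=1}^{r-1}\rho(y_l,y_{l+1}).
\]
We sum over the sequences and use $M\le n\le e^\Lambda$. The fraction of the excursions that visit at least $r$ points of $Y$ is then at most $e^{2\Lambda}2^{1-r}$. Hence
\[
M\theta\le\sum_{y\in Y}p_\pi(y)\le\sum_{r\ge1}\min\{1,e^{2\Lambda}2^{1-r}\}\le6\Lambda,
\]
which contradicts the choice of $M$.
\end{proof}

\subsection{Flows with integer sources}
A flow is an antisymmetric function on the oriented edges. The following lemma holds on any graph.

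\begin{lemma}\label{lem:charge}
Consider a finite graph with conductances $\kappa_{xy}>0$ and a set $O$ of vertices. Let $F$ be a flow whose divergence $\nu_x$ is an integer at every $x\notin O$, with $\sum_{x\notin O}\nu_x\ne0$. Then there is $x\notin O$ with $\nu_x\neq0$ such that, for every $f$ vanishing on $O$,
\[
f(x)^2\le4\Big(\sum_{yz}\frac{F(y,z)^2}{\kappa_{yz}}\Big)\Big(\sum_{yz}\kappa_{yz}(f(y)-f(z))^2\Big).
\]
\end{lemma}
\begin{proof}
Identify $O$ to a single vertex $o$. Discard the components not containing $o$, on each of which $\nu$ sums to zero. Let $\mathcal G$ be the Green function grounded at $o$, and let $\|\mu\|^2=\mu^{\top}\mathcal G\mu$. With the convention $\one_o=0$, the effective resistance is $R(x,y)=\|\one_x-\one_y\|^2$. By Thomson's principle, $\|\nu\|^2\le\sum F^2/\kappa$. It therefore suffices to find $x$ in the support of $\nu$ with $\|\one_x\|\le2\|\nu\|$.

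Among the integer vectors that are supported in the support of $\nu$ and have the same sum, let $\mu$ have the least norm. Let $X\ne\emptyset$ be its support, and let $\widehat W$ be the conductances of the Schur complement on $X\cup\{o\}$. Foster's theorem \cite{Foster} gives $\sum_{\{x,y\}}\widehat W(x,y)R(x,y)=|X|$. Since some edge ends at $o$, there is $x\in X$ with $\sum_y\widehat W(x,y)R(x,y)<2$.

Let $\sigma$ be the sign of $\mu_x$. The potential $\phi=\mathcal G\mu$ satisfies $\sum_y\widehat W(x,y)(\phi(x)-\phi(y))=\mu_x$, and so
\[
\sum_y\widehat W(x,y)\Big(\|\mu-\sigma(\one_x-\one_y)\|^2-\|\mu\|^2\Big)=-2|\mu_x|+\sum_y\widehat W(x,y)R(x,y)<0 .
\]
Some term on the left is negative. By the minimality of $\mu$ it is the term $y=o$. Thus $\|\one_x\|\le\|\mu\|+\|\mu-\sigma\one_x\|\le2\|\nu\|$.
\end{proof}

\subsection{Flows between terminals}
For an admissible pair $\pi=\{u,v\}$, ordered arbitrarily, define
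\[
J_\pi(x,y)=\frac{w_{xy}}{W(u,v)}\big(h_u(x)h_v(y)-h_u(y)h_v(x)\big).
\]
This is a unit flow from $u$ to $v$. It vanishes on every edge incident to another terminal. With $\eta=e^{-2\Lambda}$, let
\[
\alpha=\frac{h_u+\eta h_v}{\sqrt{W(u,v)}},\qquad\beta=\frac{h_v+\eta h_u}{\sqrt{W(u,v)}},\qquad H_\pi=\sqrt{\alpha\beta}.
\]
Since $h_u^2+h_v^2\le1\le g(x,x)$, we have at every free vertex
\begin{equation}\label{Hp}
H_\pi(x)^2/g(x,x)\le2p_\pi(x)+e^{-\Lambda}.
\end{equation}
We identify each edge with $[0,1]$ and extend $\alpha$ and $\beta$ linearly. They vanish at the same points, so on each edge $H_\pi$ is either linear, or positive, smooth, and concave.

\begin{lemma}\label{lem:weights}
Let $H$ be the sum of the functions $H_\pi$ over one or two admissible pairs. On the edges where $H>0$ at both ends, set $\kappa_{xy}=w_{xy}\big(\int_0^1H^{-2}\big)^{-1}$. Then, with sums taken over these edges,
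\begin{equation}\label{ground}
\sum_{xy}\kappa_{xy}\Big(\frac{\varphi(x)}{H(x)}-\frac{\varphi(y)}{H(y)}\Big)^2\le\cE(\varphi)\quad\text{if }\varphi=0\text{ on }T .
\end{equation}
Moreover, for each of the pairs, $J_\pi$ is supported on these edges and
\begin{equation}\label{energyJ}
\frac{J_\pi(x,y)^2}{\kappa_{xy}}\le5\Lambda|J_\pi(x,y)|,\qquad\sum_{xy}\frac{J_\pi(x,y)^2}{\kappa_{xy}}\le5\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
Extend $\varphi$ linearly to the edges. On an edge where $H\not\equiv0$, Picone's identity and the concavity of $H$ give
\[
\int_0^1\varphi'^2=\int_0^1H^2\big((\varphi/H)'\big)^2+\int_0^1H'(\varphi^2/H)'\ge\int_0^1H^2\big((\varphi/H)'\big)^2+\big[H'\varphi^2/H\big]_0^1 .
\]
If $H$ vanishes at an end of this edge, then that end is a terminal, $\varphi/H$ is constant, and the boundary term there is zero. Multiply by $w_{xy}$ and sum. The boundary terms vanish at the terminals. They cancel at each free vertex by the chain rule, because $\alpha$ and $\beta$ are harmonic there. Here we note that if $H_\pi$ vanishes at a free vertex, then it vanishes on all incident edges. The Cauchy--Schwarz inequality now gives \eqref{ground}.

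If $J_\pi(x,y)\ne0$, then $\alpha,\beta>0$ on the edge, and $\tau=\log(\beta/\alpha)$ satisfies $\tau'=(1-\eta^2)J_\pi(x,y)/(w_{xy}H_\pi^2)$. Since $H\ge H_\pi$,
\begin{equation}\label{tau}
0<J_\pi(x,y)^2/\kappa_{xy}\le(1-\eta^2)^{-1}J_\pi(x,y)\,(\tau(y)-\tau(x)).
\end{equation}
Both bounds in \eqref{energyJ} follow, because $|\tau|\le2\Lambda$ and $J_\pi$ is a unit flow.
\end{proof}

We next decompose $J_\pi$ into flow lines by means of a stream function, as in the square tilings of \cite{BSST}. Embed $G$ in the sphere. Thicken each vertex $x$ to a closed disc $D_x$, which we identify with a round disc, and thicken each edge to a band. On the complement of the open discs, define a continuous function $\psi_\pi$ with values in $\R/\Z$ as follows. It is constant on each face. On the band of $xy$ it is constant lengthwise and affine crosswise, with increment $J_\pi(x,y)$ from right to left. This is consistent because the divergence of $J_\pi$ is an integer at every vertex.

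Call $s\in\R/\Z$ generic if it is not the value of $\psi_\pi$ on a face. The level set of a generic $s$ consists of lengthwise segments. When oriented along $J_\pi$, they form an integer flow with the same divergence as $J_\pi$. This flow is acyclic by \eqref{tau}, so it is a simple path $\gamma_\pi(s)$ from $u$ to $v$. For uniformly distributed $s$ we obtain a random path $\gamma_\pi$ with
\begin{equation}\label{lines}
\bP(xy\in\gamma_\pi)=|J_\pi(x,y)|\le1 .
\end{equation}
For $x\ne u,v$, each generic value is taken at most twice on $\partial D_x$. The superlevel sets of a real lift of $\psi_\pi$ on $\partial D_x$ are therefore arcs. We extend $\psi_\pi$ continuously to $D_x$ by taking the convex hulls of these arcs as superlevel sets. Then $\psi_\pi$ is defined on the annulus outside $D_u$ and $D_v$, and it is constant on the disc of every other terminal. For generic $s$, the set $\Gamma_\pi(s)=\psi_\pi^{-1}(s)$ is a simple curve from $\partial D_u$ to $\partial D_v$. It follows $\gamma_\pi(s)$ and crosses each intermediate disc along a chord.

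\begin{lemma}\label{lem:transfer}
Let $\pi$ be admissible, let $Z$ be a nonempty set of free vertices, and let $\rho_0>0$. Let $B$ be the set of free $x$ with $\rho(x,z)\ge\rho_0$ for some $z\in Z$. Then
\[
\bP(\gamma_\pi\text{ meets }B)^2\le5\Lambda\rho_0^{-4}\sum_{z\in Z}\big(2p_\pi(z)+e^{-\Lambda}\big).
\]
\end{lemma}
\begin{proof}
Take $H=H_\pi$, $\varphi_z=H(z)g(\cdot,z)/g(z,z)$, $\varphi=\max_{z\in Z}\varphi_z$, and $f=\varphi/H$. Then
\[
\cE(\varphi)\le\sum_{z\in Z}\cE(\varphi_z)=\sum_{z\in Z}H(z)^2/g(z,z).
\]
Since $\alpha$ and $\beta$ are nonnegative and harmonic at the free vertices, $H(z)\ge\bP_z(x)H(x)$. Hence $f\ge\rho_0^2$ at the points of $B$ where $H>0$, whereas $f=0$ at the first vertex of $\gamma_\pi$. By \eqref{lines},
\[
\rho_0^2\,\bP(\gamma_\pi\text{ meets }B)\le\sum_{xy}|J_\pi(x,y)|\,|f(x)-f(y)| .
\]
The claim follows from the Cauchy--Schwarz inequality, \eqref{ground}, \eqref{energyJ}, and \eqref{Hp}.
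\end{proof}

\subsection{Existence of a hub}
Let $\delta=1/200$ and $U_\pi=\{x:p_\pi(x)\ge c_0\Lambda^{-2}\}$, where $c_0$ is a sufficiently small absolute constant.

\begin{lemma}\label{lem:cross}
Let $\pi_1$ and $\pi_2$ be disjoint admissible pairs. Assume that, for independent uniform $s$ and $t$, the curves $\Gamma_{\pi_1}(s)$ and $\Gamma_{\pi_2}(t)$ cross an odd number of times with probability at least $1/15$. Then
\[
\bP(\gamma_{\pi_1}\text{ meets }U_{\pi_2})\ge\delta^2\qquad\text{or}\qquad\bP(\gamma_{\pi_2}\text{ meets }U_{\pi_1})\ge\delta^2 .
\]
\end{lemma}
\begin{proof}
Write $\pi_i=\{u_i,v_i\}$, and replace the subscript $\pi_i$ by $i$.

\emph{Step 1: a strip.} The values of $\psi_1$ on $D_{u_2}$ and $D_{v_2}$ divide $\R/\Z$ into at most two open arcs. Let $A$ be one of them and let $I\subset A$ be a closed interval with generic endpoints. The two corresponding curves $\Gamma_1$ cut the annulus outside $D_{u_1}$ and $D_{v_1}$ into two topological discs. One of them is $\Omega=\psi_1^{-1}(I)$, and it does not meet $D_{u_2}$ or $D_{v_2}$. Hence $\psi=(\psi_1,\psi_2)$ lifts to a continuous map $\Omega\to I\times\R$.

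The lift of $\psi_2$ takes constant values $t_u$ and $t_v$ on the two ends of $\Omega$, and $\Theta_A=|t_u-t_v|$ does not depend on $I$. For almost all $s\in I$ and $t$, the number of crossings of $\Gamma_1(s)$ and $\Gamma_2(t)$ has the parity of the number of points of $t+\Z$ between $t_u$ and $t_v$. Therefore $\sum_A|A|\min\{1,\Theta_A\}\ge1/15$, and for one of the arcs both $|A|$ and $\Theta_A$ are at least $1/30$. In this arc we fix $I$ of length $6\delta$. Let $Q$ be the square of side $2\delta$ whose center has as coordinates the midpoint of $I$ and $(t_u+t_v)/2$.

\emph{Step 2: a vortex.} Let $\chi$ equal $0$ on $(-\infty,-1]$, equal $1$ on $[1,\infty)$, and be affine in between. For $\xi\in Q$ define
\[
\Phi_\xi(s,t)=\chi\Big(\frac{s-\xi_1}{\min\{t-\xi_2,\delta\}}\Big)\ \text{ if }t>\xi_2,\qquad\Phi_\xi(s,t)=0\ \text{ if }t\le\xi_2 .
\]
As a map into $\R/\Z$, it is continuous except at $\xi$, and it vanishes for $|s-\xi_1|\ge\delta$. Let $\Psi=\Phi_\xi\circ\psi$ on $\Omega$ and $\Psi=0$ on the rest of the annulus. The faces and bands are mapped by $\psi$ into finitely many segments. For almost every $\xi$, the function $\Psi$ is thus continuous outside the open discs.

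Let $F(x,y)$ be the increment of a real lift of $\Psi$ across the band of $xy$. The divergence $\nu_x$ of $F$ is the degree of $\Psi$ on $\partial D_x$, which is an integer. This degree is $\pm1$ at the one of $u_1,v_1$ where $\psi_2>\xi_2$, and it is $0$ at the other. At any other vertex $x$, it can be nonzero only if $\psi$ takes the value $\xi$ in $D_x\cap\Omega$. For almost every $\xi$, such a vertex lies on both $\gamma_1(\xi_1)$ and $\gamma_2(\xi_2)$, and in particular it is free. Consequently the sum of $\nu_x$ over $x\notin\pi_1\cup\pi_2$ is $\pm1$.

\emph{Step 3: its energy.} Fix an edge and let $\ell=(J_1^2+J_2^2)^{1/2}\le\sqrt2$ on it. If $\ell=0$, then $F=0$. Otherwise, a cross-section of the band meets $\Omega$ in at most two intervals. Each is mapped affinely onto a segment of length at most $\ell$.

The variation of $\Phi_\xi$ along a segment is at most $2$, since it is monotone on each of the parts $0<t-\xi_2<\delta$ and $t-\xi_2\ge\delta$. Also $|\nabla\Phi_\xi(\zeta)|\le C(1+|\zeta-\xi|^{-1})$. A segment with endpoint $\zeta$ therefore contributes at most $C\min\{1,\ell+\ell/|\zeta-\xi|\}$ to $|F|$. We average over the position of the singularity, as in \cite{HKL}, and obtain
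\[
\frac1{|Q|}\int_QF(x,y)^2\,d\xi\le C\ell^2\log(4/\ell).
\]
Let $\kappa$ be given by Lemma~\ref{lem:weights} with $H=H_1+H_2$. By \eqref{energyJ}, $\sum\ell^2/\kappa\le10\Lambda$, and $\ell^2/\kappa\le10\Lambda\ell$ on each edge. We use the first bound for the edges with $\ell\ge n^{-2}$, where $\log(4/\ell)\le C\Lambda$. We use the second for the other edges, where $\ell\log(4/\ell)\le C/n$. It follows that the mean of $\sum F^2/\kappa$ over $Q$ is at most $C\Lambda^2$. Hence $\sum F^2/\kappa\le C\Lambda^2$ for all $\xi$ in a subset of $Q$ of area at least $2\delta^2$.

\emph{Step 4: a single vertex.} For almost every such $\xi$, Lemma~\ref{lem:charge} with $O=\pi_1\cup\pi_2$ provides a free vertex $x\in\gamma_1(\xi_1)\cap\gamma_2(\xi_2)$. Taking $f=g(\cdot,x)/H$ and using \eqref{ground}, we get
\[
g(x,x)^2/H(x)^2\le C\Lambda^2g(x,x).
\]
By \eqref{Hp}, $p_1(x)+p_2(x)+e^{-\Lambda}\ge c\Lambda^{-2}$. With $\Lambda_0$ large and $c_0$ small, this gives $x\in U_1\cup U_2$. Thus, for a set of $\xi$ of area $2\delta^2$, either $\gamma_1(\xi_1)$ meets $U_2$ or $\gamma_2(\xi_2)$ meets $U_1$. The assertion follows.
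\end{proof}

\begin{theorem}\label{thm:hub}
Suppose that all pairs formed from a set of $N\ge5$ terminals are admissible. Then there is a free vertex $z$ such that, summing over these pairs,
\[
\sum_\pi p_\pi(z)\ge cN^2\Lambda^{-16}.
\]
\end{theorem}
\begin{proof}
Take five of the terminals. Draw the complete graph on them using the curves $\Gamma_\pi(s_\pi)$, with independent uniform $s_\pi$, continued radially to the centers of the terminal discs. In any drawing of $K_5$ in general position, two edges without a common endpoint cross an odd number of times, by the Hanani--Tutte theorem \cite{Hanani,Tutte}. There are $15$ such couples of edges, so one of them satisfies the assumption of Lemma~\ref{lem:cross}.

Each couple belongs to $N-4$ sets of five terminals. Hence there are at least $\binom N5/(N-4)$ ordered couples $(\pi,\pi')$ with $\bP(\gamma_{\pi'}\text{ meets }U_\pi)\ge\delta^2$. For some $\pi$, this holds for at least $(N-2)(N-3)/60\ge N^2/250$ pairs $\pi'$.

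Let $Z$ and $M\le C\Lambda^3$ be given by Lemma~\ref{lem:portal} for the set $U_\pi$. For each of these $\pi'$, Lemma~\ref{lem:transfer} with $\rho_0=1/(2M)$ gives
\[
\sum_{z\in Z}\big(2p_{\pi'}(z)+e^{-\Lambda}\big)\ge c\Lambda^{-13}.
\]
The terms $e^{-\Lambda}$ can be absorbed since $\Lambda\ge\Lambda_0$. We sum over $\pi'$ and choose the best of the at most $M$ points of $Z$.
\end{proof}

\section{Construction of the sparsifier}\label{sec:construction}
Now let $G$ be a planar network with $n$ vertices and arbitrary conductances, and let $K$ be a set of $k\ge2$ terminals. Set
\[
b=C_1n^5/\eps^2,\qquad L=\log b,
\]
where $C_1\ge16$ is an absolute constant large enough that $L\ge\Lambda_0$.

\subsection{Decomposition by scales}
For $j\in\Z$, a $j$-cluster is a connected component of the graph on $V$ formed by the edges with $w_{xy}>b^j$. The partition into clusters becomes finer as $j$ increases. Contracting the $j$-clusters gives a planar network $G_j$ with total conductance at most $3nb^j\le b^{j+1}$. Thus $b^{-j-1}G_j$ is normalized.

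For $K\subset T\subset V$, let $T_j$ be the set of $j$-clusters that meet $T$. Let $W_j$ denote the quantities $W$ of Section~\ref{sec:model} for $G_j$ with terminals $T_j$. For distinct $j$-clusters $A$ and $B$ with $B\in T_j$, define the depth
\[
d_j(A,B)=j+2-\log_bW_j(A,B)\in[1,\infty].
\]
Depth at most $i$ corresponds to weight at least $b^{1-i}$ in the normalized network. The edges leaving an $l$-cluster have total conductance at most $b^{l+1}$. Testing \eqref{schur} with the indicator of such a cluster, we obtain
\begin{equation}\label{cut}
d_j(A,B)\ge j-l+1\quad\text{if $l\le j$ and $A$, $B$ lie in different $l$-clusters.}
\end{equation}
We introduce the potential and the maximal degree
\[
\cF(T)=\sum_{j\in\Z}\ \sum_{\{A,B\}\subset T_j}d_j(A,B)^{-21},\qquad
\Delta(T)=\max_{j,X,i}\ i^{-19}\,\#\{A\in T_j:d_j(X,A)\le i\}.
\]
The maximum is over $j\in\Z$, $j$-clusters $X\notin T_j$, and integers $i\ge1$. It is attained because the counts are integers bounded by $n$, and we set $\Delta(V)=0$. The potential is finite, since $G_j$ is a point for small $j$ and equals $G$ for large $j$.

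We will use the following consequence of dyadic summation. For a family of numbers $d\ge1$,
\begin{equation}\label{dyadic}
\#\{d\le i\}\le a\,i^{20}\ \text{ for all integers }i\ge1\quad\Longrightarrow\quad\sum d^{-21}\le2^{21}a .
\end{equation}

\begin{lemma}\label{lem:F}
It holds that $\cF(T)\le C(\Delta(T)+1)|T|$.
\end{lemma}
\begin{proof}
Fix an integer $i\ge1$. Let $S_j$ be the set of elements of $T_j$ that share their $(j-i)$-cluster with another element of $T_j$. By \eqref{cut}, every pair in $T_j$ of depth at most $i$ lies in $S_j$. We have $|S_j|\le2(|T_j|-|T_{j-i}|)$, and so $\sum_j|S_j|\le2i|T|$.

Apply Lemma~\ref{lem:count} to $b^{-j-1}G_j$ with $t=b^{1-i}$. Since $t^2/(8n^4)\ge b^{1-2i}$, we may take $D=\Delta(T)(2i)^{19}$. The number of terms of $\cF(T)$ with depth at most $i$ is therefore at most $C(\Delta(T)+1)i^{20}|T|$, and \eqref{dyadic} applies.
\end{proof}

\subsection{Selection of the Steiner vertices}

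\begin{lemma}\label{lem:step}
If $\Delta=\Delta(T)\ge5$, then there is $v\in V\setminus T$ such that
\[
\cF(T\cup\{v\})\le\cF(T)+2^{21}\Delta-c\Delta^2L^{-17}.
\]
\end{lemma}
\begin{proof}
We first estimate the new terms created by an arbitrary $v\notin T$. Let $X_j$ be the $j$-cluster of $v$, and let $j_0$ be the least $j$ with $X_j\notin T_j$. Nothing changes for $j<j_0$. For $j\ge j_0$ the new terms are $d_j(X_j,A)^{-21}$ with $A\in T_j$, and $d_j(X_j,A)\ge j-j_0+1$ by \eqref{cut}. New terms of depth at most $i$ thus occur on at most $i$ scales, and their number is at most $\Delta i^{20}$. By \eqref{dyadic}, the new terms sum to at most $2^{21}\Delta$. By \eqref{update}, none of the old terms increases.

We now choose $v$. Let $j,X,i$ attain the maximum in the definition of $\Delta$. There are $N=\Delta i^{19}\ge5$ clusters $A\in T_j$ with $d_j(X,A)\le i$. By \eqref{clique}, each pair of them has weight at least $b^{2-2i}$ in $b^{-j-1}G_j$, and so has depth at most $2i-1$. Theorem~\ref{thm:hub} with $\Lambda=2iL$ gives a $j$-cluster $z\notin T_j$ with
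\[
\sum_\pi p_\pi(z)\ge c\Delta^2i^{38}(iL)^{-16}.
\]
Let $v$ be any vertex of $z$. By \eqref{update}, adding $v$ raises the depth of $\pi$ by at least $p_\pi(z)/L$, a number in $[0,1]$. The term of $\pi$ therefore decreases by at least $21(2i)^{-22}p_\pi(z)/L$. The total decrease is at least $c\Delta^2L^{-17}$, since $38-16-22=0$.
\end{proof}

\begin{lemma}\label{lem:select}
There is a set $T$ with $K\subset T\subset V$, $|T|\le2k$, and $\cF(T)\le CkL^{17}$.
\end{lemma}
\begin{proof}
Let $C_2$ be a large constant. Start with $T=K$ and add the vertex of Lemma~\ref{lem:step} as long as $\Delta(T)>C_2L^{17}$, but at most $k$ times. If we reach a set with $\Delta(T)\le C_2L^{17}$, then Lemma~\ref{lem:F} gives the result.

Otherwise we perform $k$ steps. By Lemmas~\ref{lem:step} and~\ref{lem:F}, each of them decreases $\cF$ by at least $c\Delta^2L^{-17}\ge c\cF^2k^{-2}L^{-17}$. Each step thus increases $1/\cF$ by at least $ck^{-2}L^{-17}$, and at the end $1/\cF\ge ck^{-1}L^{-17}$.
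\end{proof}

\subsection{Approximation on a single subdomain}

\begin{theorem}\label{thm:single}
Let $G$ be a planar network with $n$ vertices and let $K$ be a set of $k\ge2$ terminals. Then $(G,K)$ has an $\eps$-sparsifier with at most $2k$ vertices and at most $Ck\log^{17}(n/\eps)$ edges.
\end{theorem}
\begin{proof}
Let $T$ be given by Lemma~\ref{lem:select}. A block is a triple $(j,A,B)$, where $\{A,B\}\subset T_j$ is an unordered pair of clusters that lie in the same $(j-3)$-cluster but in different $(j-2)$-clusters. Every pair of distinct vertices of $T$ has one vertex in $A$ and one in $B$ for exactly one block. The weight of the block is
\[
\overline W(A,B)=\sum_{u\in A\cap T,\ v\in B\cap T}W^T(u,v)\le b^{j-1},
\]
where the bound is obtained as in \eqref{cut}. Choose $r_A\in A\cap T$ and $r_B\in B\cap T$. Define $\widetilde G$ on the vertex set $T$ by including, for each block with $\overline W(A,B)\ge b^{j-4}$, an edge $r_Ar_B$ of conductance $\overline W(A,B)$.

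We first estimate the error. Let $S_G^T(\varphi)=1$. Two vertices $u,v\in T$ in the same $l$-cluster are joined by a path of resistance at most $nb^{-l}$, so $(\varphi(u)-\varphi(v))^2\le nb^{-l}$. For a pair $u,v$ in the block $(j,A,B)$, it follows that
\[
W^T(u,v)^{1/2}\,\big|(\varphi(u)-\varphi(v))-(\varphi(r_A)-\varphi(r_B))\big|\le2\sqrt{n/b}\le1 .
\]
Each term in \eqref{schur} is at most $1$, so moving it to $r_Ar_B$ changes it by at most $6\sqrt{n/b}$. An omitted block then contributes at most $b^{j-4}nb^{3-j}=n/b$. The total error is at most $\frac72n^2\sqrt{n/b}\le\eps$. Thus $\widetilde G$ is an $\eps$-sparsifier of $(G,T)$. Minimizing over the values on $T\setminus K$ shows that it is an $\eps$-sparsifier of $(G,K)$.

It remains to count the edges. Consider a retained block and let $l=j+7$. Let $\varphi$ be the indicator of $A$, of $B$, or of $A\cup B$. Let $a=S_G^T(\varphi)$ and $a'=S_{G_l}^{T_l}(\varphi)$, so that $a\le a'\le b^{j+1}$. If $\varphi$ is constant on $T$, both vanish. Otherwise they are the effective conductances between the terminals with $\varphi=1$ and those with $\varphi=0$.

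The unit current flow in $G_l$ is acyclic. It therefore extends along spanning trees of the $l$-clusters to a unit flow in $G$ that carries at most one unit on each tree edge. Thomson's principle gives $1/a\le1/a'+nb^{-l}$, and hence
\[
0\le a'-a\le nb^{2j+2-l}=nb^{j-5}\le\tfrac12b^{j-4}.
\]
We have $2\overline W(A,B)=S_G^T(\one_A)+S_G^T(\one_B)-S_G^T(\one_{A\cup B})$, and the same identity holds in $G_l$. The sum of $W_l(A',B')$ over $A',B'\in T_l$ with $A'\subset A$ and $B'\subset B$ is therefore at least $b^{j-4}/2$. One of its at most $n^2$ terms is at least $b^{j-5}$, which means that $d_l(A',B')\le14$. The triple $(l,A',B')$ determines the block. Consequently $\widetilde G$ has at most $14^{21}\cF(T)\le CkL^{17}$ edges.
\end{proof}

\subsection{Non-overlapping domain decomposition}
To remove the dependence on $n$ we use two known results.
\begin{itemize}
\item[(A)] Every network with $k\ge2$ terminals has an $\eps$-sparsifier that is a reweighted minor of it and has at most $Ck\log k/\eps^2$ edges \cite{LS}.
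\item[(B)] For $r$ larger than an absolute constant, the edges of a planar graph with $n$ vertices can be partitioned into subgraphs with at most $r$ vertices each. The partition can be chosen so that the vertices belonging to more than one subgraph, counted with multiplicity, number at most $Cn/\sqrt r$ \cite{Frederickson}.
\end{itemize}
We refer to the connected components $G^{(i)}$ of the subgraphs in (B) as subdomains. Let $K_i$ consist of the vertices of $G^{(i)}$ that belong to $K$ or to another subdomain. Then
\begin{equation}\label{dd}
\sum_i|K_i|\le k+Cn/\sqrt r,\qquad S_G^{\cup_iK_i}(\varphi)=\sum_iS_{G^{(i)}}^{K_i}(\varphi|_{K_i}).
\end{equation}
Subdomains with $|K_i|=1$ contribute nothing and are discarded. By \eqref{dd}, replacing each of the others by an $\eps$-sparsifier of $(G^{(i)},K_i)$ gives an $\eps$-sparsifier of $(G,K)$. If the replacements are minors, the result is a minor of $G$ and is again planar. We iterate this step, following the bootstrapping used for distance emulators in \cite{CKT}, and arrive at our main theorem.

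\begin{theorem}\label{thm:main}
For every planar network $G$, every set $K$ of $k\ge2$ terminals, and every $0<\eps\le1/2$, there is an $\eps$-sparsifier of $(G,K)$ with at most $Ck$ vertices and at most $Ck\log^{17}(1/\eps)$ edges.
\end{theorem}
\begin{proof}
Let $t_0=C_3\eps^{-8}$, with $C_3$ a large constant. Suppose that the current network has $tk$ vertices, with $t\ge t_0$. Decompose it with $r=\lceil t^2\rceil$, so that $\sum_i|K_i|\le Ck$. Apply (A) on each subdomain with accuracy $t^{-1/8}$. The result is a planar network with at most $Ckt^{1/4}\log t$ edges, and hence with at most $k\sqrt t$ vertices.

We repeat this until there are fewer than $t_0k$ vertices. Each value of $t$ is at most the square root of the previous one, so the accuracies used sum to at most $2t_0^{-1/8}\le\eps/8$.

Finally, decompose with $r=\lceil t_0^2\rceil$, so that again $\sum_i|K_i|\le Ck$. Apply Theorem~\ref{thm:single} on each subdomain with accuracy $\eps/4$. The result has at most $Ck$ vertices and at most $Ck\log^{17}(4r/\eps)\le Ck\log^{17}(1/\eps)$ edges. Its Schur complement on $K$ lies between $(1-3\eps/8)S_G^K$ and $e^{3\eps/8}S_G^K\le(1+\eps)S_G^K$.
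\end{proof}

\section{Lower bound}\label{sec:lower}
In this section we show by counting that a power of $\log(1/\eps)$ is needed in Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:lower}
Let $\eps$ be sufficiently small and let $\log(1/\eps)\le k\le1/\eps$. There is a planar network with at most $k$ terminals such that each of its $\eps$-sparsifiers has at least $ck\log^{1/6}(1/\eps)$ edges.
\end{theorem}
\begin{proof}
Let $q=\lfloor\log^{1/6}(1/\eps)\rfloor$, which is large. Consider the square network with $q\times q$ free vertices, $4q$ pendant terminals, and $N=2q(q+1)$ edges. The map $w\mapsto S(w)$ from the conductances to the matrix of the Schur complement is injective \cite{CM}. By the constant rank theorem, some $N\times N$ minor of its Jacobian is not identically zero.

The entries of the Jacobian are $(h_u(x)-h_u(y))(h_v(x)-h_v(y))$. They are bounded by $1$, and their derivatives are bounded by $2$ when $w\ge1$. By Cramer's rule, the minor equals $P/D^{2N}$. Here $D$ is the determinant of the free block of the Laplacian, and $P$ is a nonzero integer polynomial of degree at most $2q^2N$. Thus $P(w^0)\ne0$ at some integer point $w^0\in[1,2q^2N+1]^N$. At this point $\log D\le Cq^2\log q$, so the least singular value of the Jacobian is at least $\exp(-2q^5)$.

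With $\sigma=\exp(-3q^5)\ge\eps^{0.1}$, it follows that
\[
\max_{u,v}|S_{uv}(w)-S_{uv}(w')|\ge\sigma\|w-w'\|_\infty\quad\text{for }w,w'\in w^0+[0,\sigma]^N .
\]
A grid of spacing $\eps^{1/2}$ in this cube has at least $\eps^{-0.4N}$ points. Join $\lfloor k/(4q)\rfloor$ copies of the square network in a chain by unit edges between terminals, and choose the conductances of each copy from the grid. We obtain at least $\eps^{-kq/10}$ planar networks. Their Schur complements have norm at most $q^5$, and any two differ in norm by at least $\eps^{0.6}$.

Suppose that each of them has an $\eps$-sparsifier with at most $m$ edges. We may assume $m\le k^2\le\eps^{-2}$. We round the conductances of each sparsifier in three steps. First, raise those below $\eps^5$ to $\eps^5$. By the maximum principle, this changes the Schur complement by at most $2m\eps^5$ in norm. Next, lower those above $\eps^{-5}$ to $\eps^{-5}$. By Thomson's principle, this increases the pseudoinverse of the Schur complement by at most $mk\eps^5\le\eps^2$ in norm. Finally, round every conductance to a power of $1+\eps$.

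The resulting Schur complement is within $q^{11}\eps<\eps^{0.6}/2$ of that of the original network. Distinct networks of the family therefore have distinct rounded sparsifiers. Each rounded sparsifier has at most $m+1$ vertices, and there are $O(\eps^{-1}\log(1/\eps))$ possible conductances. Their number is thus at most $\eps^{-6m}$, which gives $m\ge kq/60$.
\end{proof}

\section{Conclusions}\label{sec:concl}
We showed that the Schur complement of a planar network on $k$ terminals can be approximated to relative accuracy $\eps$ by a network with $O(k)$ vertices and $O(k\log^{17}(1/\eps))$ edges, uniformly in the conductances. We also showed that a polylogarithmic factor is necessary. The construction promotes a small number of hubs to terminals, merges entries between strongly connected clusters, and assembles the resulting subdomain operators.

Several questions remain open. They include the optimal power of the logarithm, the existence of a planar sparsifier of comparable size, and a construction in nearly linear time. For graphs excluding a fixed minor, the counting and decomposition steps have direct analogues, and the missing ingredient is a counterpart of Theorem~\ref{thm:hub}.

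\end{document}
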